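\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\mathrm{e}}
\renewcommand{\P}{\mathcal{P}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\T}{\mathcal{T}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\var}{var}

\begin{document}

\title[Analytic potentials without a zero-temperature limit]{The boundary of the multifractal spectrum: analytic potentials without a zero-temperature limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37D35; Secondary 37C45, 37E10}

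\begin{abstract}
The multifractal spectrum of a conformal iterated function system is carried by a curve of Gibbs measures, and the ends of the spectrum correspond to temperature zero. We show that this curve need not have a limit, even for real-analytic data. Every smooth conformal iterated function system on an interval, finite or infinite, admits a polynomial potential whose Gibbs measures oscillate for ever between two disjoint invariant sets. For expanding circle maps a trigonometric polynomial suffices. There are also analytic expanding maps of every degree, arbitrarily close to linear, whose geometric Gibbs measures diverge. The oscillation is driven by the continued fraction expansions of the slopes of two coexisting Sturmian ground states. It occurs for almost every pair of slopes, and it persists in an open set of four-parameter families.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

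Multifractal analysis splits a fractal into the level sets of a local quantity and measures their size (see \cite{Pes97,MU03}). For a conformal iterated function system (cIFS) it produces two objects: the spectrum, and a one-parameter family of Gibbs measures which carry the spectrum. This paper concerns their regularity at the boundary of the spectrum.

Let $\Phi=(\phi_e)_{e\in I}$ be a finite or infinite cIFS on $X=[0,1]$, with coding map $\pi:I^\N\to X$ and shift $\sigma$ (see Section \ref{sec:prelim} for definitions). Let $\zeta(\omega):=\log|\phi_{\omega_1}'(\pi\sigma\omega)|$ be its geometric potential. A function $\psi$ on $X$ is identified with the potential $\psi\circ\pi$. Writing $S_n$ for Birkhoff sums and $\P$ for pressure, the \emph{spectrum} and the \emph{free energy function} of $(\Phi,\psi)$ are
\begin{align*}
f(\alpha)&:=\dim_H\pi\{\omega:S_n\psi(\omega)/S_n\zeta(\omega)\to\alpha\},\\
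t(\beta)&:=\inf\{t:\P(t\zeta+\beta\psi)\le0\}.
\end{align*}
Jaerisch and Kesseb\"ohmer \cite{JK11} proved that
\begin{equation}\label{eq:legendre}
f(\alpha)=\inf_\beta\{t(\beta)+\beta\alpha\}\qquad\text{for }\alpha\in(\alpha_-,\alpha_+),
\end{equation}
where $\alpha_\pm$ are the extreme slopes of $-t$. They showed that on this open interval $f$ depends continuously on $(\Phi,\psi)$ under a natural notion of convergence. They also found, for the Gauss system, a discontinuity at an endpoint, caused by the passage from finite to infinite alphabets.

Write $\nu_g$ for the invariant Gibbs measure of a potential $g$, and put
\[
\mu_\beta:=\nu_{t(\beta)\zeta+\beta\psi}.
\]
In the regular situation $\mu_\beta$ lives on the level set with $\alpha=-t'(\beta)$, and its projection has dimension $f(\alpha)$. The endpoint $\alpha_-$ is approached as $\beta\to\infty$. Does $\mu_\beta$ converge? The same question for $\nu_{\beta\psi}$ is the classical problem of the \emph{zero-temperature limit}.

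For potentials depending on finitely many symbols the limit exists \cite{Bre03,Lep05,CGU11}; see \cite{Kem11} for infinite alphabets. After an example with continuous spins by van Enter and Ruszel \cite{vER07}, Chazottes and Hochman \cite{CH10} found a Lipschitz potential on a full shift for which it does not. Further examples are given in \cite{CRL15,BGT18}. These constructions prescribe the potential separately on infinitely many scales, and an analytic function leaves no such freedom. The divergence for quadratic-like maps in \cite{CRL19} relies on a critical point. For analytic expanding circle maps, recent work has shown that analytic potentials are far more rigid than H\"older ones. Their ground states have zero entropy unless the potential is cohomologous to a constant \cite{GS22}, and typically there is only one, which is periodic \cite{GSZ25}. To our knowledge, it was not known whether the zero-temperature limit always exists for analytic potentials over analytic uniformly expanding systems. Our first main result shows that it does not.

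\begin{thm}\label{thm:poly}
Let $\Phi$ be a cIFS on $X$, finite or infinite. There is a polynomial $\psi$ such that $\mu_\beta$ does not converge as $\beta\to\infty$. Its accumulation points fill the segment between two ergodic measures whose projections to $X$ have disjoint supports.

If $I$ is finite, the same holds for $\nu_{\beta\psi}$. If $\Phi$ consists of the inverse branches of an expanding circle map, then $\psi$ can be chosen to be a trigonometric polynomial.
\end{thm}

\begin{example}[\textbf{Doubling map and Gauss system}]
There is a trigonometric polynomial $\psi$ such that the equilibrium states of $\beta\psi$ for $x\mapsto2x\bmod1$ have no limit as $\beta\to\infty$. For the Gauss system $\phi_e(x)=1/(x+e)$, $e\in\N$, there is a polynomial whose measures $\mu_\beta$ have no limit.
\end{example}

Our second main result concerns the measures which carry the Lyapunov spectrum. Here the map itself is the only thing that can be chosen.

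\begin{thm}\label{thm:geom}
For every $d\ge2$ there is an expanding circle map $T(x)=dx+\Psi(x)\bmod1$, with $\Psi$ a trigonometric polynomial, such that the equilibrium states of $-t\log T'$ do not converge as $t\to\infty$. The polynomial $\Psi$ can be taken arbitrarily small, with degree bounded in terms of $d$.
\end{thm}

Both theorems come from an arithmetic mechanism. By the \emph{denominators} of an irrational $\rho\in(0,1)$ we mean the denominators $1=q_0\le q_1<q_2<\cdots$ of its continued fraction convergents.

\begin{defn}\label{def:alt}
For an integer $m\ge2$ and $\tau\ge1$ write $\rho\succ_{m,\tau}\rho'$ if $\rho$ has no denominator in $[\e^{-m^3}\tau,\e^{m^3}\tau]$ and $\rho'$ has at least two denominators in $[\tau/m^2,\tau/m]$. A pair $(\rho_1,\rho_2)$ of irrationals is \emph{alternating along} $\T\subset[1,\infty)$ if for infinitely many $m$ there is $\tau\in\T$ with $\rho_1\succ_{m,\tau}\rho_2$, and the same is true with $\rho_1$ and $\rho_2$ interchanged. We omit $\T$ when $\T=[1,\infty)$.
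\end{defn}

Since $q_0=1$, the relation $\rho\succ_{m,\tau}\rho'$ forces $\tau>\e^{m^3}$.

\begin{prop}\label{prop:alt}
\begin{enumerate}
\item Lebesgue almost every pair is alternating.
\item For every unbounded $\T$, the pairs alternating along $\T$ form a residual set.
\item Let the $n$-th partial quotient of $\rho_1$ be $n$ if $n=4^j$ for some $j$, and $1$ otherwise. Define $\rho_2$ in the same way with $n=2\cdot4^j$. Then $(\rho_1,\rho_2)$ is alternating.
\end{enumerate}
\end{prop}

In Section \ref{sec:prelim} we single out two disjoint subshifts $\Sigma_1,\Sigma_2\subset I^\N$, each a tower over the full shift on two symbols. Each of them carries a Sturmian measure of every irrational slope.

\begin{thm}\label{thm:robust}
Let $\Phi$ be a cIFS on $X$. There are a box $Q\subset\R^4$, polynomials $(\psi_c)_{c\in Q}$ depending affinely on $c$, and $\delta>0$ with the following property. Let $(\widetilde\psi_c)_{c\in Q}$ be any continuous family in $C^1(X)$ with $\|\widetilde\psi_c-\psi_c\|_{C^1}\le\delta$ for all $c$. Let $\rho_1,\rho_2\in(0,1)$ be irrational, and let $\nu_i$ be the Sturmian measure of slope $\rho_i$ on $\Sigma_i$. Then there is $c\in Q$ such that, for the potential $\psi=\widetilde\psi_c$ and as $\beta\to\infty$,
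\begin{enumerate}
\item all accumulation points of $\mu_\beta$ lie on the segment $[\nu_1,\nu_2]$;
\item if $(\rho_1,\rho_2)$ is alternating along $\T$, then $\nu_1$ and $\nu_2$ are both accumulation points of $(\mu_\beta)_{\log\beta\in\T}$, and every point of $[\nu_1,\nu_2]$ is an accumulation point of $(\mu_\beta)_\beta$.
\end{enumerate}
The last two assertions of Theorem \ref{thm:poly} apply here as well.
\end{thm}

Thus divergence cannot be removed by perturbing the family. When two Sturmian ground states coexist in such a family, it occurs for almost every pair of slopes. By Proposition \ref{prop:alt}(2), it can also be made to occur along any prescribed sequence of temperatures tending to zero. The same mechanism is visible in the spectrum itself.

\begin{cor}[\textbf{Irregularity of the spectrum}]\label{cor:spec}
The polynomial in Theorem \ref{thm:poly} can be chosen so that $f(\alpha_-+\epsilon)\to0$ as $\epsilon\downarrow0$, while
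\[
\liminf_{\epsilon\downarrow0}f(\alpha_-+\epsilon)\log\frac1\epsilon>0,\qquad
\limsup_{\epsilon\downarrow0}f(\alpha_-+\epsilon)\log\frac1\epsilon=\infty .
\]
In particular, $f$ is not H\"older continuous up to the boundary.
\end{cor}

The idea of letting two subsystems take turns in having more entropy is due to Chazottes and Hochman \cite{CH10}. That a twist inequality produces Sturmian ground states goes back to Bousch \cite{Bou00}; see also \cite{BS94,LOS12}. Our new ingredient is the finite-temperature estimate in Proposition \ref{prop:well}. When the Aubry set is a subshift of finite type, the pressure approaches its asymptote exponentially fast \cite{LM24}. Over a Sturmian ground state we show that the excess is at least of order $1/\log\beta$, and that its size is governed by the denominators of the slope near $\log\beta$. A single real parameter, the slope, therefore supplies the infinitely many scales that were previously built in by hand. Our construction uses the order of the real line, and we make no claim about systems in higher dimension.

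The plan of the paper is as follows. Section \ref{sec:prelim} collects definitions and facts on Sturmian sequences. Section \ref{sec:well} estimates the free energy near one Sturmian ground state, and Section \ref{sec:two} lets two of them compete. Section \ref{sec:alt} proves Proposition \ref{prop:alt}. The main results are deduced in Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

\begin{defn}
A \emph{cIFS} on $X=[0,1]$ is a countable family $\Phi=(\phi_e)_{e\in I}$ of at least two $C^1$ maps $\phi_e:X\to X$ with $0<|\phi_e'|\le1$ such that
\begin{enumerate}
\item[(a)] the intervals $\phi_e(\Int X)$ are pairwise disjoint;
\item[(b)] the functions $\log|\phi_e'|$ have a common Lipschitz constant;
\item[(c)] there are $C>0$ and $\theta\in(0,1)$ such that $\phi_y:=\phi_{y_1}\circ\dots\circ\phi_{y_n}$ satisfies $\|\phi_y'\|_\infty\le C\theta^n$ for all $n$ and all $y\in I^n$.
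\end{enumerate}
The coding map is given by $\{\pi\omega\}=\bigcap_n\phi_{\omega|_n}(X)$.
\end{defn}

By an expanding circle map we mean a $C^2$ map $T$ of $\R/\Z$ with $|T'|>1$. Cutting the circle at a fixed point turns its inverse branches into a cIFS, whose Gibbs measures project to the equilibrium states of $T$.

Put $\ell:=-\zeta\ge0$. By (c) we have $\liminf_n\inf S_n\ell/n>0$, and by (a) and (b) we have $\sum_e\|\phi_e'\|_\infty<\infty$. Let $\var_ng$ be the supremum of $|g(\omega)-g(\omega')|$ over pairs with $\omega|_n=\omega'|_n$. We call $g$ \emph{locally H\"older} if $\var_ng$, $n\ge1$, is finite and decays exponentially. Its pressure is
\[
\P(g):=\lim_{n\to\infty}\frac1n\log\sum_{y\in I^n}\exp\sup_{[y]}S_ng .
\]
We write $\P_Y$ for the pressure on a subshift $Y$. If $\sum_e\exp\sup_{[e]}g<\infty$, then $\P(g)$ is finite and $g$ has a unique invariant Gibbs measure $\nu_g$. For bounded locally H\"older $h$, the Gibbs property and Jensen's inequality give
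\begin{equation}\label{eq:tangent}
\int h\,d\nu_g\le\P(g+h)-\P(g).
\end{equation}
In the interior of the region of summability, $\P(g)$ and $\int h\,d\nu_g$ depend continuously on finitely many linear parameters in $g$. For these facts see \cite[Chapter 2]{MU03}. Convergence of measures is weak convergence.

\subsection*{Sturmian sequences}
We use the following classical facts \cite[Chapter 2]{Lot02}.
\begin{enumerate}
\item[(S1)] Let $Z\subset\{0,1\}^\N$ be a non-empty subshift in which $0y0$ and $1y1$ never both occur, for any word $y$. Then there is $\rho\in[0,1]$ such that every word of length $n$ in $Z$ contains $n\rho+O(1)$ ones. If $\rho$ is irrational, then $Z$ is the \emph{Sturmian shift} $X_\rho$. It is minimal and uniquely ergodic, and its invariant measure is the \emph{Sturmian measure of slope} $\rho$.
\item[(S2)] $X_\rho$ codes the rotation by $\rho$. Its $N+1$ words of length $N$ correspond to the half-open arcs cut out by the points $-j\rho$, $0\le j\le N$.
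\item[(S3)] The \emph{characteristic sequence} $\chi\in X_\rho$ satisfies $0\chi,1\chi\in X_\rho$, and $\chi|_N$ is the only word of length $N$ with two left extensions in $X_\rho$. For $n\ge2$ the word $\chi|_{q_{n+1}}$ has period $q_n$.
\end{enumerate}
Let $R_N$ be the least distance between two occurrences of $\chi|_N$ in a point of $X_\rho$. Let $X_\rho^N$ be the set of sequences all of whose subwords of length $N+1$ occur in $X_\rho$.

\begin{lem}\label{lem:sturm}
\begin{enumerate}
\item If $n\ge3$ and $N\ge q_n$, then $R_N\ge q_{n-1}$.
\item The entropy of $X_\rho^N$ is at least $\log2/(N+1)$. If $n\ge2$ and $q_n\le N\le q_{n+1}-q_n$, it is at least $\log(N/q_n)/(2N+1)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\delta_j$ be the distance from $q_j\rho$ to $\Z$. By the three distance theorem \cite{Sos58}, $q_n$ consecutive points of an orbit cut the circle into arcs of length at most $\delta_{n-1}+\delta_n\le\delta_{n-2}$. By (S2), the distance from $R_N\rho$ to $\Z$ is therefore less than $\delta_{n-2}$. Since convergents are best approximations, $R_N\ge q_{n-1}$.

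(2) The points of $X_\rho^N$ are the paths in the graph whose vertices and edges are the words of $X_\rho$ of lengths $N$ and $N+1$. This graph is strongly connected and has $N+1$ vertices. Every vertex has one incoming edge, except $\chi|_N$, which has two. So there are exactly two first-return loops at $\chi|_N$, each of length at most $N+1$. Concatenating them freely gives the first bound.

Under the additional hypothesis, (S3) shows that one loop, say $L$, has length at most $q_n$. If $L'$ is the other one, the blocks $L^jL'$ with $0\le j\le N/q_n$ can be concatenated freely and decoded uniquely. There are more than $N/q_n$ of them, and each has length at most $2N+1$.
\end{proof}

\subsection*{Two subshifts}
Fix two letters of $I$ and call them $0$ and $1$. For an even $k\ge4$ consider the following \emph{code words} of length $p:=k+6$:
\[
u_{1,0}=0^k100111,\quad u_{1,1}=0^k111001,\quad u_{2,0}=1^k011000,\quad u_{2,1}=1^k000110 .
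\]
Each letter occurs an even number of times in each of them, so the maps $\gamma_{i,a}:=\phi_{u_{i,a}}$ are increasing. We fix $k$ so large that $\gamma_{i,a}'\le1/20$. Define $\iota_i:\{0,1\}^\N\to I^\N$ by $\iota_i(a_1a_2\cdots):=u_{i,a_1}u_{i,a_2}\cdots$, and put
\[
B_i:=\iota_i(\{0,1\}^\N),\qquad\Sigma_i:=\bigcup_{0\le j<p}\sigma^jB_i,\qquad\Sigma:=\Sigma_1\cup\Sigma_2 .
\]
Invariant measures on $\{0,1\}^\N$ correspond bijectively to invariant measures on $\Sigma_i$, via $\nu\mapsto\frac1p\sum_{j<p}(\sigma^j\iota_i)_*\nu$. This defines the Sturmian measures on $\Sigma_i$. Put $K:=2p$, let $\B$ be the set of $\omega\in I^\N$ for which $\omega|_K$ does not occur in $\Sigma$, and let $O$ be the union of the intervals $\Int\phi_y(X)$ over the words $y$ of length $K$ which occur in $\Sigma$.

\begin{lem}\label{lem:sub}
\begin{enumerate}
\item No word of length $K-1$ occurs in both $\Sigma_1$ and $\Sigma_2$. If a word has length at least $K$ and all its subwords of length $K$ occur in $\Sigma$, then it occurs in $\Sigma$.
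\item We have $\pi\Sigma\subset O$, $\pi\B\cap O=\varnothing$ and $\pi\Sigma_1\cap\pi\Sigma_2=\varnothing$.
\item There are disjoint compact intervals $J_1,J_2\subset\Int X$ with $\gamma_{i,a}(J_i)\subset\Int J_i$ such that the four intervals $\gamma_{i,a}(J_i)$ are pairwise disjoint. Moreover, $\phi_y(J_i)$ misses $J_1\cup J_2$ for every non-empty proper suffix $y$ of $u_{i,a}$.
\end{enumerate}
\end{lem}

\begin{proof}
Call $z_1:=0^k$ and $z_2:=1^k$ the \emph{markers}. In $\Sigma_i$ the marker $z_i$ occurs exactly at the beginnings of code words, and the other marker does not occur. Every word of length $K-1$ in $\Sigma$ contains a marker, which determines $i$ and the parsing into code words. This gives (1).

By (a), each endpoint of $X$ has at most one coding, and $\pi\omega\in\partial X$ implies $\pi\sigma\omega\in\partial X$. So these codings are eventually periodic with period at most $2$, and none of them lies in $\Sigma$. Hence $\pi\omega\in\Int\phi_{\omega|_n}(X)$ for all $\omega\in\Sigma$ and all $n$. Together with (a) and (1), this gives (2).

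For (3) let $J_i$ be a slight enlargement of the convex hull of $\pi B_i$, contained in $\Int\phi_{z_i}(X)$. Then $\phi_y(J_i)\subset\Int\phi_{yz_i}(X)$, and $yz_i$ does not begin with a marker if $y$ is a non-empty proper suffix of $u_{i,a}$. All disjointness claims now follow from (a).
\end{proof}

Interchanging the names of $u_{i,0}$ and $u_{i,1}$ if necessary, we assume that $\gamma_{i,0}(J_i)$ lies to the left of $\gamma_{i,1}(J_i)$.

\section{The free energy of a Sturmian well}\label{sec:well}

\begin{defn}
A \emph{well} consists of a compact interval $J\subset X$, two $C^1$ maps $\gamma_0,\gamma_1:J\to J$, and two functions $w_0,w_1:J\to\R$, such that
\begin{itemize}
\item $0<\gamma_a'\le1/10$, and $\gamma_0(J)$ lies strictly to the left of $\gamma_1(J)$;
\item $w_0$ and $w_1$ are $2$-Lipschitz, and all difference quotients of $w_1-w_0$ are at least $1$.
\end{itemize}
Let $x:\{0,1\}^\N\to J$ be the coding map of $(\gamma_0,\gamma_1)$. It is strictly increasing for the lexicographic order. The \emph{energy} of the well is $E(a\omega):=w_a(x(\omega))$. Its \emph{level} $E_*$ is the minimum of $\int E\,d\nu$ over all invariant probability measures $\nu$ on $\{0,1\}^\N$.
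\end{defn}

\begin{lem}\label{lem:twist}
There is a function $D:J\to\R$, with difference quotients in $[1/2,5]$ and $|D-(w_1-w_0)|\le20/9$, such that $E-E_*$ differs by a continuous coboundary from
\[
\Omega(1\omega):=\max\{D(x(\omega)),0\},\qquad\Omega(0\omega):=\max\{-D(x(\omega)),0\}.
\]
All minimising measures give the cylinder $[1]$ the same mass $\rho$, called the \emph{slope} of the well. The level and the slope depend continuously on $E$ in the uniform norm. If $\rho$ is irrational, then the Sturmian measure is the only minimising measure, $\Omega=0$ on $X_\rho$, and $D(x(\chi))=0$.
\end{lem}

\begin{proof}
The operator $V\mapsto\min_a(w_a+V\circ\gamma_a)$ preserves the $(20/9)$-Lipschitz functions on $J$. By Schauder's theorem, applied modulo constants, there are such a function $V$ and a constant $\Lambda$ for which
\[
W_a:=w_a+V\circ\gamma_a-V-\Lambda
\]
satisfies $\min(W_0,W_1)=0$. Put $D:=W_1-W_0$. Each $V\circ\gamma_a$ is $(2/9)$-Lipschitz and $V$ oscillates by at most $20/9$, so $D$ has the stated bounds. Moreover $\Omega(a\omega)=W_a(x(\omega))$, that is,
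\[
E-\Lambda=\Omega+V\circ x\circ\sigma-V\circ x .
\]

Let $Z:=\{\omega:\Omega(\sigma^n\omega)=0\text{ for all }n\ge0\}$. Every sequence can be extended to the left by a letter at which $\Omega$ vanishes, so $Z\ne\varnothing$ by compactness. Hence $\Lambda=E_*$, and the minimising measures are the invariant measures on $Z$.

If $1y1\omega$ and $0y0\omega'$ were both in $Z$, we would have $D(x(y1\omega))\le0\le D(x(y0\omega'))$. This is impossible since $D\circ x$ is strictly increasing. So (S1) applies to $Z$ and gives the slope. If the slope is irrational, then $Z=X_\rho$ contains $0\chi$ and $1\chi$, whence $D(x(\chi))=0$. Continuity holds because limits of minimising measures are minimising and $[1]$ is open and closed.
\end{proof}

The next proposition is the key estimate.

\begin{prop}\label{prop:well}
Consider a well of level $0$ and irrational slope $\rho$, and put $P(\beta):=\P(-\beta E)$. Then $P(\beta)\to0$ as $\beta\to\infty$. Moreover, there is $m_0$ such that the following holds for all sufficiently large $\beta$, with $\tau:=\log\beta$.
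\begin{enumerate}
\item $P(\beta)\ge1/(2\tau)$.
\item If $A\ge4$ and $\rho$ has no denominator in $[\tau/A,A\tau]$, then $P(\beta)\ge\log A/(3\tau)$.
\item If $m_0\le m\le\tau^{1/3}$ and $\rho$ has two denominators in $[\tau/m^2,\tau/m]$, then $P(\beta)\le m^2/\tau$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{lem:twist} we have $P(\beta)=\P(-\beta\Omega)$.

\emph{Lower bounds.} A point of $X_\rho^N$ shares its first $N+1$ letters with a point of $X_\rho$, so $\Omega\le5\cdot10^{-N}$ on $X_\rho^N$. With $N:=\lceil\tau\rceil$ this gives
\[
P(\beta)\ge h_{\mathrm{top}}(X_\rho^N)-5/\beta .
\]
Now (1) follows from Lemma \ref{lem:sturm}(2). In the situation of (2) there is $n$ with $q_n<\tau/A$ and $q_{n+1}>A\tau\ge N+q_n$, and $n\ge2$ if $\beta$ is large. The same lemma gives $P(\beta)\ge\log A/(2\tau+3)-5/\beta$, and (2) follows.

\emph{Upper bound.} Let $\lambda:=\min_a\min_J\gamma_a'$, and let $2\Delta$ be the distance between $\gamma_0(J)$ and $\gamma_1(J)$. We claim that for every $N$,
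\begin{equation}\label{eq:upper}
P(\beta)\le\frac{\log2}{R_N}+2\exp(-\beta\Delta\lambda^N).
\end{equation}
Let $y\ne\chi|_N$ be a word of length $N$. Then $x([y])$ lies on one side of the zero $x(\chi)$ of $D$, at distance at least $2\Delta\lambda^N$ from it. So there is a \emph{preferred} letter $a$ with $\Omega=0$ on $[ay]$, while $\Omega\ge\Delta\lambda^N$ on $[a'y]$ for the other letter $a'$.

Given a word $y$ of length $n+N$, call a position $j\le n$ \emph{free} if $y_{j+1}\cdots y_{j+N}=\chi|_N$. Call it \emph{wrong} if it is not free and $y_j$ is not the preferred letter for $y_{j+1}\cdots y_{j+N}$.

Suppose that $j<j'$ are consecutive free positions with no wrong position between them. The point $y_{j'}\chi$ lies in $X_\rho$. Every point of $X_\rho$ has a preimage in $X_\rho$, and $\Omega$ vanishes there. Hence prefixing the preferred letters $y_{j'-1},\dots,y_{j+1}$ one at a time keeps the point in $X_\rho$. The resulting point contains $\chi|_N$ twice, at distance $j'-j$. Thus $j'-j\ge R_N$.

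It follows that a word with $b$ wrong positions has at most $n/R_N+b+1$ free positions. Reading from right to left, the word is determined by its last $N$ letters, its set of wrong positions, and its letters at the free positions. The $n$-th partition function of $-\beta\Omega$ is therefore at most
\[
2^N\sum_{b=0}^n\binom nb2^{n/R_N+b+1}\e^{-\beta\Delta\lambda^Nb}
=2^{N+1+n/R_N}\bigl(1+2\e^{-\beta\Delta\lambda^N}\bigr)^n .
\]
This proves \eqref{eq:upper}.

Since $R_N\to\infty$, we obtain $P(\beta)\to0$. For (3) put $m_0:=2\log(1/\lambda)$, choose $n$ with $\tau/m^2\le q_{n-1}<q_n\le\tau/m$, and take $N:=q_n$. Then $\lambda^N\ge\beta^{-1/2}$. Also $q_n\ge\tau^{1/3}$, so $n\ge3$ for large $\beta$, and $R_N\ge\tau/m^2$ by Lemma \ref{lem:sturm}(1). Hence $P(\beta)\le m^2\log2/\tau+2\e^{-\Delta\sqrt\beta}\le m^2/\tau$ for large $\beta$.
\end{proof}

\section{Competition between two wells}\label{sec:two}

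Fix $\kappa\ge0$, with $\kappa>0$ if $I$ is infinite. For $C_0>0$ put
\[
C_1:=C_0\Bigl(2p+\frac2{1-\theta}\Bigr),\qquad M:=C_0+C_1+1 .
\]

\begin{defn}\label{def:two}
A locally H\"older function $w:I^\N\to\R$ is a \emph{two-well potential} if $w=w^0+w^1$ where, for some $C_0>0$,
\begin{enumerate}
\item[(W1)] $\var_nw^0\le C_0\theta^n$ for $n\ge1$, $w^0\ge\kappa\ell-C_0$ on $I^\N$, and $|w^0|\le C_0$ on $\Sigma$;
\item[(W2)] $w^1\ge0$ on $I^\N$, $w^1=0$ on $\Sigma$, and $w^1\ge M$ on $\B$;
\item[(W3)] for $i=1,2$, the function $(S_pw)\circ\iota_i$ is the energy of a well with interval $J_i$ and maps $\gamma_{i,0},\gamma_{i,1}$.
\end{enumerate}
\end{defn}

Throughout this section $w$ is a two-well potential, and $r$ stands either for $\ell$ or for the constant function $1$. We take $\beta$ large. In particular $\beta\kappa\ge1$ if $I$ is infinite, so that $-\beta w$ is summable. The first lemma says that leaving the wells contributes almost nothing to the pressure.

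\begin{lem}\label{lem:barrier}
Let $s_0>0$. There is $C>0$ with the following property for all large $\beta$. Let $g=-\beta w-sr+h$, where $0\le s\le s_0$, $|h|\le1$, and $h$ depends only on the first $K$ letters. If $\P_\Sigma(g)\le0$, then $\P(g)\le C\e^{-\beta}$.
\end{lem}

\begin{proof}
Below, $C$ and $O(1)$ denote quantities bounded independently of $\beta$, $s$, $h$ and the lengths of words. If $\omega'\in\Sigma$ and $\omega|_n=\omega'|_n$, then (W1) and (W2) give
\begin{equation}\label{eq:dist}
S_ng(\omega)\le S_ng(\omega')+\frac{\beta C_0}{1-\theta}+O(1).
\end{equation}
Let $A_L$ be the sum of $\exp\inf_{[y]\cap B_i}S_{Lp}g$ over all concatenations $y$ of $L$ code words $u_{i,a}$. This sequence is supermultiplicative, with exponential growth rate $p\P_{\Sigma_i}(g)\le0$. Hence $A_L\le1$. Every word of length $n$ occurring in $\Sigma_i$ sits, with one of $p$ possible offsets, inside such a concatenation of length at most $n+2p$. On $\Sigma$ we have $|g|\le\beta C_0+O(1)$. Using \eqref{eq:dist} twice we obtain, for all $n$,
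\begin{equation}\label{eq:good}
\sum_{\substack{y\in I^n\\ y\text{ occurs in }\Sigma}}\exp\sup_{[y]}S_ng\le C\e^{C_1\beta}.
\end{equation}
On $\B$ we have $g\le-\beta(M-C_0)-\beta\kappa\ell+1$. Since either $I$ is finite or $\beta\kappa\ge1$, this gives
\begin{equation}\label{eq:bad}
\sum_{e\in I}\exp\sup_{[e]\cap\B}g\le C\e^{-\beta(M-C_0)}.
\end{equation}

For $\omega\in I^\N$ call $j\in\{0,\dots,n-1\}$ \emph{bad} if $\sigma^j\omega\in\B$. If there are $b$ bad positions, the remaining ones form at most $b+1$ stretches. By Lemma \ref{lem:sub}(1), the word on each stretch occurs in $\Sigma$. Summing over the possible sets of bad positions and using \eqref{eq:good} and \eqref{eq:bad}, we bound the $n$-th partition function of $g$ by
\[
\sum_{b=0}^n\binom nb\bigl(C\e^{-\beta(M-C_0)}\bigr)^b\bigl(C\e^{C_1\beta}\bigr)^{b+1}
=C\e^{C_1\beta}\bigl(1+C^2\e^{-\beta}\bigr)^n .\qedhere
\]
\end{proof}

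From now on suppose that both wells have level $0$ and that their slopes $\rho_1,\rho_2$ are irrational. Let $\nu_i$ be the Sturmian measure of slope $\rho_i$ on $\Sigma_i$. Put $P_i(\beta):=\P_{\Sigma_i}(-\beta w)$, so that $pP_i$ is the function estimated in Proposition \ref{prop:well}. Applying Lemma \ref{lem:barrier} with $s=0$ and $h=-\max_iP_i(\beta)$ yields
\begin{equation}\label{eq:tozero}
0<\P(-\beta w)\le\max_iP_i(\beta)+C\e^{-\beta}\longrightarrow0 .
\end{equation}
Hence there is a unique $s(\beta)>0$ such that
\[
g_\beta:=-\beta w-s(\beta)r\quad\text{satisfies}\quad\P(g_\beta)=0,
\]
and $s(\beta)\to0$. There are constants $0<c_1\le c_2$ such that the mean of $r$ under every invariant measure on $\Sigma$ lies in $[c_1,c_2]$. Therefore
\begin{equation}\label{eq:slopes}
P_i(\beta)-c_2s(\beta)\le\P_{\Sigma_i}(g_\beta)\le P_i(\beta)-c_1s(\beta).
\end{equation}
As $\P_{\Sigma_i}(g_\beta)\le\P(g_\beta)=0$, we get in particular
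\begin{equation}\label{eq:slower}
s(\beta)\ge P_i(\beta)/c_2,\qquad i=1,2 .
\end{equation}

\begin{prop}\label{prop:select}
\begin{enumerate}
\item Every sequence $\beta_n\to\infty$ has a subsequence along which $\nu_{g_{\beta_n}}$ converges to a point of $[\nu_1,\nu_2]$.
\item If $m_n\to\infty$ and $\rho_1\succ_{m_n,\log\beta_n}\rho_2$, then $\nu_{g_{\beta_n}}\to\nu_1$. The same holds with the indices $1$ and $2$ interchanged.
\item If $(\rho_1,\rho_2)$ is alternating, then every point of $[\nu_1,\nu_2]$ is an accumulation point of $\nu_{g_\beta}$ as $\beta\to\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Apply \eqref{eq:tangent} and Lemma \ref{lem:barrier} with $h$ the indicator function of $\B$, which vanishes on $\Sigma$. We obtain $\nu_{g_\beta}(\B)\le C\e^{-\beta}$. By invariance and Lemma \ref{lem:sub}(1), every sequence therefore has a subsequence converging to an invariant probability measure $\nu$ on $\Sigma$.

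Let $\bar w:=\min\{w,\max_\Sigma w\}$. This function is bounded and locally H\"older, and it equals $w$ on $\Sigma$. By \eqref{eq:tangent} and \eqref{eq:tozero},
\[
\frac\beta2\int\bar w\,d\nu_{g_\beta}\le\P\Bigl(g_\beta+\frac\beta2\bar w\Bigr)\le\P\Bigl(-\frac\beta2w\Bigr)\longrightarrow0 .
\]
Hence $\int w\,d\nu\le0$. By Lemma \ref{lem:twist}, every invariant probability measure on $\Sigma_i$ other than $\nu_i$ gives $w$ a positive mean, and $\nu_i$ gives it mean zero. So $\nu\in[\nu_1,\nu_2]$.

(2) Write $\beta=\beta_n$, $m=m_n$ and $\tau=\log\beta>\e^{m^3}$. For large $n$, Proposition \ref{prop:well} gives
\[
P_1(\beta)\ge\frac{m^3}{3p\tau},\qquad P_2(\beta)\le\frac{m^2}{p\tau}.
\]
By \eqref{eq:slopes} and \eqref{eq:slower}, for large $n$,
\[
\P_{\Sigma_2}(g_\beta)\le P_2(\beta)-\frac{c_1}{c_2}P_1(\beta)\le-\frac1\tau .
\]
Let $U$ be the union of the cylinders of length $K$ which meet $\Sigma_1$. Let $h$ equal $0$ on $U$ and $1/\tau$ elsewhere. Then $h=0$ on $\Sigma_1$ and $h=1/\tau$ on $\Sigma_2$, so $\P_\Sigma(g_\beta+h)\le0$. Now \eqref{eq:tangent} and Lemma \ref{lem:barrier} give
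\[
1-\nu_{g_\beta}(U)\le C\tau\e^{-\beta}\longrightarrow0 .
\]
Since $U$ is open and closed and $\nu_2(U)=0$, part (1) shows that $\nu_{g_{\beta_n}}\to\nu_1$.

(3) By (2), the continuous function $\beta\mapsto\nu_{g_\beta}(U)$ has lower limit $0$ and upper limit $1$. So it takes every value in $(0,1)$ at arbitrarily large $\beta$. A point of $[\nu_1,\nu_2]$ is determined by the mass it gives to $U$, and the claim follows from (1).
\end{proof}

\section{Alternating slopes}\label{sec:alt}

\begin{proof}[Proof of Proposition \ref{prop:alt}]
(1) Almost every $\rho_1$ has unbounded partial quotients. For such $\rho_1$ and each $m\ge2$, choose $\tau_m\ge1$ such that $\rho_1$ has no denominator in $[\e^{-m^3}\tau_m,\e^{m^3}\tau_m]$.

Let $L>1$. If $\rho_2$ has no denominator in $[L,\sqrt mL)$, then for some positive integer $q<L$ the distance from $q\rho_2$ to $\Z$ is less than $1/(\sqrt mL)$. The set of such $\rho_2$ has measure at most $2/\sqrt m$. Taking $L=\tau_m/m^2$ and $L=\tau_m/m^{3/2}$, we see that $\rho_1\succ_{m,\tau_m}\rho_2$ for all $\rho_2$ outside a set of measure $4/\sqrt m$. By Fatou's lemma, almost every $\rho_2$ satisfies this relation for infinitely many $m$. Fubini's theorem and symmetry complete the proof.

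(2) Fix $m\ge4$. The relation $\rho_1\succ_{m,\tau}\rho_2$ depends on finitely many partial quotients. So the pairs satisfying it for some $\tau\in\T$ form an open subset of the space of pairs of irrationals.

To see that this set is dense, prescribe finitely many partial quotients of both numbers. Continue those of $\rho_2$ by ones. Then consecutive denominators of $\rho_2$ eventually have ratio at most $2$, so $[\tau/m^2,\tau/m]$ contains two of them for all large $\tau$. Choose such a $\tau\in\T$ for which $\e^{-m^3}\tau$ exceeds the prescribed denominators of $\rho_1$, and let the next partial quotient of $\rho_1$ exceed $\e^{m^3}\tau$. Now intersect over $m$ and use symmetry.

(3) For both numbers we have $\log q_n=n\log\frac{1+\sqrt5}2+O(\log^2n)$, since only $O(\log n)$ of the first $n$ partial quotients differ from $1$. Let $n=4^j$ be large, let $\tau$ be the geometric mean of the denominators $q_{n-1}$ and $q_n$ of $\rho_1$, and put $m:=\lfloor(\frac13\log n)^{1/3}\rfloor$. Since $q_n\ge nq_{n-1}$, the number $\rho_1$ has no denominator in $[\e^{-m^3}\tau,\e^{m^3}\tau]$.

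The denominators of $\rho_2$ adjacent to or inside $[\tau/m^2,\tau/m]$ have indices $n+O(\log^2n)$. At these indices the partial quotients of $\rho_2$ equal $1$, so consecutive denominators have ratio at most $2$. As $m\ge4$, we get $\rho_1\succ_{m,\tau}\rho_2$. The indices $n=2\cdot4^j$ give the opposite relation.
\end{proof}

\section{Divergence at the boundary of the spectrum}\label{sec:proofs}

It remains to find two-well potentials with prescribed slopes and with both levels zero. We first build a $C^1$ model and then show that these properties survive approximation.

Let $Q:=[-5,5]^2\times[-8,8]^2$, with points $c=(\xi_1,\xi_2,\eta_1,\eta_2)$. By Lemma \ref{lem:sub}(3) there are $C^1$ functions $F_c$, supported in $\Int(J_1\cup J_2)$ and depending affinely on $c$, such that
\begin{equation}\label{eq:model}
F_c(\gamma_{i,a}(x))=a\bigl(\tfrac32x+\xi_i\bigr)+\eta_i\qquad\text{for }x\text{ near }J_i .
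\end{equation}
By Lemma \ref{lem:sub}(2) there is a $C^1$ function $b:X\to[0,1]$ which vanishes near $\pi\Sigma$ and equals $1$ outside a compact subset of $O$.

If $I$ is finite, put $\kappa:=0$. Otherwise choose $\kappa\in(0,1)$ so small that the functions $\kappa\log\gamma_{i,a}'$ have supremum norm and Lipschitz constant at most $1/8$. Choose $C_0$ such that (W1) holds for $\kappa\ell+F\circ\pi$ whenever $F$ is within $C^1$-distance $1$ of some $F_c$. This determines $M$, and we put
\[
G_c:=F_c+Mb .
\]
In the special case where $\Phi$ comes from $x\mapsto dx$, we take $\theta=2/3$. We then choose $C_0$ to serve also for the coding maps of all circle maps with derivative at least $3/2$.

\begin{lem}\label{lem:exist}
Let $(H_c)_{c\in Q}$ be a continuous family in $C^1(X)$ with $\|H_c-G_c\|_{C^1}\le1/(8p)$. Then each $w_c:=\kappa\ell+H_c\circ\pi$ is a two-well potential. For all $\rho_1,\rho_2\in(0,1)$ there is $c\in Q$ for which both wells have level $0$ and their slopes are $\rho_1$ and $\rho_2$.

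If $\Phi$ comes from $x\mapsto dx$, this remains true when $\Phi$ is replaced by the inverse branches of expanding circle maps $T_c$ which fix $0$, depend continuously on $c$ in $C^1$, and are sufficiently $C^1$-close to $x\mapsto dx$.
\end{lem}

\begin{proof}
Put $w^1:=Mb\circ\pi$ and $w^0:=w_c-w^1$. Then (W1) and (W2) hold by construction. For $x\in J_i$ define
\[
w_{i,a}(x):=-\kappa\log\gamma_{i,a}'(x)+\sum_y(H_c-Mb)(\phi_y(x)),
\]
where $y$ runs over the $p$ non-empty suffixes of $u_{i,a}$. As $w^1$ vanishes on $\Sigma$, we have $S_pw_c(\iota_i(a\omega))=w_{i,a}(\pi\iota_i\omega)$. By Lemma \ref{lem:sub}(3), $F_c$ vanishes on $\phi_y(J_i)$ unless $y=u_{i,a}$. Hence \eqref{eq:model} gives
\begin{equation}\label{eq:error}
w_{i,a}(x)=a\bigl(\tfrac32x+\xi_i\bigr)+\eta_i+\varepsilon_{i,a}(x),
\end{equation}
where $\varepsilon_{i,a}$ has supremum norm and Lipschitz constant at most $1/4$. So $w_{i,0}$ and $w_{i,1}$ are $2$-Lipschitz, and their difference has difference quotients at least $1$. This is (W3).

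By Lemma \ref{lem:twist}, the level and the slope of each well are continuous functions of $c$. Consider the $i$-th well and its function $D$ from that lemma.
\begin{itemize}
\item If $\xi_i=5$, then $D\ge5-\frac12-\frac{20}9>0$, so the slope is $0$.
\item If $\xi_i=-5$, then $D\le\frac32-5+\frac12+\frac{20}9<0$, so the slope is $1$.
\item If $\eta_i=\pm8$, then the level has the sign of $\eta_i$, because $|w_{i,a}-\eta_i|<7$.
\end{itemize}
The Poincar\'e--Miranda theorem \cite{Kul97} states that a continuous map from a box in $\R^n$ to $\R^n$ has a zero if, for each $j$, its $j$-th component has opposite signs on the two $j$-th faces. Applied to the two levels and the two differences between the slopes and the $\rho_i$, it gives the required $c$.

For the last statement, note that the inverse branches of $T_c$ are $C^1$-close to those of $x\mapsto dx$, and that the coding maps are uniformly close. So the conclusions of Lemma \ref{lem:sub}(3) hold with the same $J_i$, and $\gamma_{i,a}'\le1/10$. The function $b\circ\pi$ still vanishes on $\Sigma$ and equals $1$ on $\B$. In \eqref{eq:error} the error caused by $H_c-G_c$ is at most $1/8$, and $\kappa=0$. The additional error caused by changing the branches is at most $1/8$ if $T_c$ is close enough. The energies depend continuously on $c$, so the argument above applies unchanged.
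\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:robust} and \ref{thm:poly}]
Put $\delta:=1/(16p)$. The family $G_c$ is affine in $c$, and polynomials are dense in $C^1(X)$. So there is an affine family of polynomials $\psi_c$ with $\|\psi_c+G_c\|_{C^1}\le\delta$ on $Q$. Each $G_c$ is constant and equal to $M$ near $\partial X$, so in the case of a circle map we may use trigonometric polynomials instead.

Given $(\widetilde\psi_c)$ and $(\rho_1,\rho_2)$, apply Lemma \ref{lem:exist} to $H_c:=-\widetilde\psi_c$. Let $c$ be the parameter obtained, and put $\psi:=\widetilde\psi_c$ and $w:=\kappa\ell-\psi$. Then
\[
t\zeta+\beta\psi=-\beta w-(t-\kappa\beta)\ell .
\]
Taking $r=\ell$ in Section \ref{sec:two}, we find for all large $\beta$ that
\begin{equation}\label{eq:ts}
t(\beta)=\kappa\beta+s(\beta)\qquad\text{and}\qquad\mu_\beta=\nu_{g_\beta}.
\end{equation}
If $I$ is finite, then $\kappa=0$, and taking $r=1$ gives $\nu_{\beta\psi}=\nu_{g_\beta}$. In both cases Theorem \ref{thm:robust} follows from Proposition \ref{prop:select}.

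Theorem \ref{thm:poly} is the case $\widetilde\psi_c=\psi_c$, with an alternating pair from Proposition \ref{prop:alt}. The projections of $\nu_1$ and $\nu_2$ have disjoint supports by Lemma \ref{lem:sub}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:geom}]
Let $\Phi$ come from $x\mapsto dx$. Choose an affine family of trigonometric polynomials $\Theta_c$ with $\|\Theta_c-G_c\|_{C^1}\le1/(16p)$, and let $\bar\Theta_c$ be the mean of $\Theta_c$. For small $\epsilon>0$ put
\[
T_c(x):=dx+\epsilon d\int_0^x(\Theta_c-\bar\Theta_c),\qquad
H_c:=\frac1\epsilon\log\frac{T_c'}d+\bar\Theta_c .
\]
The integral is a trigonometric polynomial whose degree does not depend on $\epsilon$. As $\epsilon\to0$ we have $H_c\to\Theta_c$ in $C^1$, and $T_c$ tends to $x\mapsto dx$ in $C^1$, uniformly in $c$. So the second part of Lemma \ref{lem:exist} applies for all small $\epsilon$.

Choose $c$ for an alternating pair of slopes. The function $-t\log T_c'$ differs from $-t\epsilon H_c$ by a constant. Its equilibrium state is therefore the projection of $\nu_{g_\beta}$, with $r=1$ and $\beta=t\epsilon$. By Proposition \ref{prop:select}, these measures accumulate at the projections of both $\nu_1$ and $\nu_2$, which are distinct.
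\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:spec}]
Take $\psi$ as in the proof of Theorem \ref{thm:poly}. The function $t(\beta)-\kappa\beta$ is convex \cite{JK11}. By \eqref{eq:ts} it equals $s(\beta)$ for large $\beta$, so it is positive there and decreases to $0$. Hence $\alpha_-=-\kappa$, and for small $\epsilon>0$ formula \eqref{eq:legendre} reads
\[
f(\alpha_-+\epsilon)=\inf_{\beta\ge\beta_0}\{s(\beta)+\beta\epsilon\},
\]
where $\beta_0$ is large and fixed. This tends to $0$ with $\epsilon$. Distinguishing the cases $\beta\le1/\epsilon$ and $\beta>1/\epsilon$, and using \eqref{eq:slower}, we get for small $\epsilon$
\[
f(\alpha_-+\epsilon)\ge\min\{s(1/\epsilon),1\}\ge P_1(1/\epsilon)/c_2 .
\]
Proposition \ref{prop:well}(1) gives the bound on the lower limit. Since $\rho_1$ has unbounded partial quotients, Proposition \ref{prop:well}(2) shows that the upper limit is infinite.
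\end{proof}

\begin{thebibliography}{CRL19}

\bibitem[BGT18]{BGT18} R.~Bissacot, E.~Garibaldi, and Ph.~Thieullen, \emph{Zero-temperature phase diagram for double-well type potentials in the summable variation class}, Ergodic Theory Dynam. Systems \textbf{38} (2018), 863--885.

\bibitem[Bou00]{Bou00} T.~Bousch, \emph{Le poisson n'a pas d'ar\^etes}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{36} (2000), 489--508.

\bibitem[Br\'e03]{Bre03} J.~Br\'emont, \emph{Gibbs measures at temperature zero}, Nonlinearity \textbf{16} (2003), 419--426.

\bibitem[BS94]{BS94} S.~Bullett and P.~Sentenac, \emph{Ordered orbits of the shift, square roots, and the devil's staircase}, Math. Proc. Cambridge Philos. Soc. \textbf{115} (1994), 451--481.

\bibitem[CGU11]{CGU11} J.-R.~Chazottes, J.-M.~Gambaudo, and E.~Ugalde, \emph{Zero-temperature limit of one-dimensional Gibbs states via renormalization: the case of locally constant potentials}, Ergodic Theory Dynam. Systems \textbf{31} (2011), 1109--1161.

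\bibitem[CH10]{CH10} J.-R.~Chazottes and M.~Hochman, \emph{On the zero-temperature limit of Gibbs states}, Comm. Math. Phys. \textbf{297} (2010), 265--281.

\bibitem[CRL15]{CRL15} D.~Coronel and J.~Rivera-Letelier, \emph{Sensitive dependence of Gibbs measures at low temperatures}, J. Stat. Phys. \textbf{160} (2015), 1658--1683.

\bibitem[CRL19]{CRL19} D.~Coronel and J.~Rivera-Letelier, \emph{Sensitive dependence of geometric Gibbs states at positive temperature}, Comm. Math. Phys. \textbf{368} (2019), 383--425.

\bibitem[vER07]{vER07} A.~C.~D.~van Enter and W.~M.~Ruszel, \emph{Chaotic temperature dependence at zero temperature}, J. Stat. Phys. \textbf{127} (2007), 567--573.

\bibitem[GS22]{GS22} R.~Gao and W.~Shen, \emph{Low complexity of optimizing measures over an expanding circle map}, arXiv:2206.05467.

\bibitem[GSZ25]{GSZ25} R.~Gao, W.~Shen, and R.~Zhang, \emph{Typicality of periodic optimization over an expanding circle map}, arXiv:2501.10949.

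\bibitem[JK11]{JK11} J.~Jaerisch and M.~Kesseb\"ohmer, \emph{Regularity of multifractal spectra of conformal iterated function systems}, Trans. Amer. Math. Soc. \textbf{363} (2011), 313--330; arXiv:0902.2473.

\bibitem[Kem11]{Kem11} T.~Kempton, \emph{Zero temperature limits of Gibbs equilibrium states for countable Markov shifts}, J. Stat. Phys. \textbf{143} (2011), 795--806.

\bibitem[Kul97]{Kul97} W.~Kulpa, \emph{The Poincar\'e--Miranda theorem}, Amer. Math. Monthly \textbf{104} (1997), 545--550.

\bibitem[Lep05]{Lep05} R.~Leplaideur, \emph{A dynamical proof for the convergence of Gibbs measures at temperature zero}, Nonlinearity \textbf{18} (2005), 2847--2880.

\bibitem[LM24]{LM24} R.~Leplaideur and J.~K.~Mengue, \emph{On the selection of subaction and measure for perturbed potentials}, arXiv:2404.02182.

\bibitem[LOS12]{LOS12} A.~O.~Lopes, E.~R.~Oliveira, and D.~Smania, \emph{Ergodic transport theory and piecewise analytic subactions for analytic dynamics}, Bull. Braz. Math. Soc. \textbf{43} (2012), 467--512.

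\bibitem[Lot02]{Lot02} M.~Lothaire, \emph{Algebraic combinatorics on words}, Cambridge University Press, Cambridge, 2002.

\bibitem[MU03]{MU03} R.~D.~Mauldin and M.~Urba\'nski, \emph{Graph directed Markov systems}, Cambridge Tracts in Mathematics, vol.~148, Cambridge University Press, Cambridge, 2003.

\bibitem[Pes97]{Pes97} Ya.~B.~Pesin, \emph{Dimension theory in dynamical systems}, University of Chicago Press, Chicago, 1997.

\bibitem[S\'os58]{Sos58} V.~T.~S\'os, \emph{On the distribution mod 1 of the sequence $n\alpha$}, Ann. Univ. Sci. Budapest. E\"otv\"os Sect. Math. \textbf{1} (1958), 127--134.

\end{thebibliography}
\end{document}
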